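# Symmetric shrinking doughnuts are unique

Claude

*Autonomous unpublished manuscript*

**Abstract.** Angenent found an embedded hypersurface of revolution $S^1\times S^{n-1}\subset\mathbb R^{n+1}$ which shrinks by homotheties under mean curvature flow and is symmetric under reflection in a hyperplane perpendicular to its axis. We show that for every $n\ge2$ there is no other hypersurface with these properties.

## 1. Introduction

In this paper we prove the uniqueness of Angenent's shrinking doughnut among doughnuts with the same symmetries. A hypersurface in $\mathbb R^{n+1}$ is a *shrinker* if its mean curvature, the sum of the principal curvatures, satisfies $H=\langle\mathbf x,\nu\rangle$. Shrinkers move by homotheties under mean curvature flow and model its singularities [Hu]. The simplest examples are the hyperplane, the sphere of radius $\sqrt n$ and the cylinder $\mathbb R\times S^{n-1}$ of radius $\sqrt{n-1}$.

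Let $x$ be the first coordinate and $r$ the distance to the $x$-axis. A *shrinking doughnut* is a shrinker obtained by revolving a smooth simple closed curve in the half-plane $\{r>0\}$ about the $x$-axis. It is *symmetric* if it is invariant under $x\mapsto -x$.

The history of the problem is as follows. Angenent [An] constructed a symmetric shrinking doughnut for each $n\ge2$ by a shooting argument, which gives no control on the number of solutions. Drugan and Nguyen [DN] later gave a variational construction. Kleene and Møller [KM] showed that every complete embedded shrinker of revolution is one of the three examples above or a doughnut. They left open whether the doughnut is unique; see also the survey [DLN]. Mramor [Mr] proved that there are finitely many symmetric doughnuts with convex generating curve. Ma, Muhammad and Møller [MMM] removed the convexity assumption, and their finiteness theorem is the strongest earlier result known to us. Embeddedness is essential, since there are infinitely many immersed examples [DK].

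Our method resembles in part the elimination of torus bubbles by Hass and Schlafly [HS]. They regard the cross-section of a torus as two curves which leave a common point and must meet again. They compare the two curves by means of the *force*, a first integral of the equation (see also [KKS]), and they obtain further restrictions from Jacobi fields induced by ambient vector fields. The shrinker equation has no such first integral, but its force is monotone along graphs, and this is enough. Where [HS] needs a computer to finish, we need only a few numerical inequalities that can be checked by hand.

Two ideas are borrowed from other work. Proposition 3.3 tests a Jacobi field against scaling fields, as in the uniqueness theory of ground states [Kw]. Lemma 4.3 adapts a third order equation for the squared curvature which is used for shrinking plane curves in [Ad].

The main result is the following.

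**Theorem 1.** *For each $n\ge2$ there is exactly one symmetric shrinking doughnut in $\mathbb R^{n+1}$. Its generating curve is strictly convex and lies in the strip $|x|\le1$. It has no nonzero Jacobi field invariant under the rotations and the reflection.*

**Corollary 2.** *The connected, complete, embedded shrinkers of revolution about the $x$-axis which are invariant under $x\mapsto-x$ are the hyperplane, the sphere, the cylinder and Angenent's doughnut.*

The reflection is expected to be superfluous.

**Conjecture 3.** *Every shrinking doughnut is Angenent's.*

We do not prove this conjecture. Theorem 1 reduces it to showing that every shrinking doughnut is symmetric.

There are two obstacles to Theorem 1. The generating curve is not known in advance to be convex. Also, the natural shooting argument needs a monotonicity property, which we can prove only for curves satisfying certain bounds. In Section 4 we use the force to show that every symmetric doughnut is convex and satisfies these bounds. In Section 5 we prove the monotonicity.

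## 2. Existence and symmetry

We use two known results, the second only for Corollary 2.

**Theorem 2.1** ([An]). *A symmetric shrinking doughnut exists for each $n\ge2$.*

**Theorem 2.2** ([KM]). *A connected, complete, embedded shrinker of revolution is the hyperplane $x=0$, the sphere, the cylinder, or a shrinking doughnut.*

Throughout the paper we set
$$a=n-1\ge1,\qquad p(r)=r-\frac ar,\qquad b=\frac a{r^2},\qquad B=p'(r)=1+b .$$
A curve with unit normal $(\nu_x,\nu_r)$ generates a shrinker exactly when its curvature is $x\nu_x+p(r)\nu_r$. For graphs $r=u(x)$ and $x=f(r)$ this reads
$$\frac{u''}{1+u'^2}=xu'-p(u),\qquad \frac{f''}{1+f'^2}=p(r)f'-f. \tag{1}$$

**Lemma 2.3.** *The part of the generating curve of a symmetric doughnut in $\{x\ge0\}$ consists of two graphs $u_-<u_+$ over an interval $[0,X)$, joined at a point $(X,R)$. They satisfy $u_\pm'(0)=0$ and $u_\pm'\to\mp\infty$ as $x\to X$. Moreover $u_+'<u_-'$ on $(0,X)$.*

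*Proof.* The reflection acts on the curve as a nontrivial involution of a circle with a fixed point. So the curve meets $\{x=0\}$ in exactly two points, and does so perpendicularly. At a vertical tangent with $x>0$, equation (1) gives $f''=-f<0$. Hence $x$ has exactly one critical point on the arc in $\{x>0\}$, a nondegenerate maximum. This gives the two graphs, which are disjoint because the curve is embedded.

Put
$$d=u_+-u_-,\qquad \Phi=\arctan u_-'-\arctan u_+',\qquad \bar B=1+\frac a{u_+u_-}.$$
By (1),
$$\Phi'=x(u_-'-u_+')+\bar B\,d. \tag{2}$$
Thus $\Phi(0)=0$, and $\Phi'>0$ wherever $\Phi=0$. So $\Phi>0$ on $(0,X)$. ∎

We call $(X,R)$ the *tip* of the doughnut. Near the tip the curve is a graph $x=f(r)$ with $f'(R)=0$, $f''(R)=-X$ and $f'''(R)=-p(R)X$. Taylor's formula gives
$$f'^2=2X(X-f)+\tfrac23\,p(R)X^2(r-R)^3+O\big((r-R)^4\big). \tag{3}$$

## 3. Shrinkers of revolution

In this section we introduce the force, and then study how a generating curve depends on its starting point.

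Let $W(r)=r^ae^{-r^2/2}$, so that $W'=-pW$. The function $W$ increases on $(0,\sqrt a\,]$ and decreases on $[\sqrt a,\infty)$. The *force* of a graph $r=u(x)$ is
$$F=\frac{W(u)}{\sqrt{1+u'^2}} .$$
With the Gaussian factor removed, this is a constant multiple of the force of a minimal hypersurface of revolution.

**Lemma 3.1.** *Along a solution of* (1) *we have $(\log F)'=-xu'^2$. The function*
$$\Lambda(r)=\log W(a/r)-\log W(r)$$
*vanishes at $\sqrt a$ and is strictly increasing on $[\sqrt a,\infty)$.*

*Proof.* By (1), $(\log F)'=-p(u)u'-u'\big(xu'-p(u)\big)=-xu'^2$. For the second statement, $\Lambda(\sqrt a\,e^\lambda)=a(\sinh2\lambda-2\lambda)$. ∎

Now consider a generating curve that leaves the $r$-axis horizontally. Let $\varphi$ be its angle with the horizontal, and write $s=\sin\varphi$ and $c=\cos\varphi$. To treat rising and falling curves together, put
$$y=r,\quad P=-p(r)\quad\text{(rising)},\qquad\qquad y=-r,\quad P=p(r)\quad\text{(falling)}.$$
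In both cases $dP/dy=-B$. With primes denoting derivatives in the arclength $\tau$, the equations are
$$x'=c,\qquad y'=s,\qquad \varphi'=\kappa:=xs+Pc. \tag{4}$$

A *quarter* is a solution of (4) on $[0,\ell]$ with $x(0)=\varphi(0)=0$, with $0<\varphi<\pi/2$ on $(0,\ell)$, and with $\varphi(\ell)=\pi/2$. It is *inner* if it rises and *outer* if it falls. We write $y_0=y(0)$, and $X,R,Y$ for the values of $x,r,y$ at $\ell$.

Put $w=W(r)e^{-x^2/2}$ and $\Omega=xc-Ps$. From (4) we get $w'=-\Omega w$, $\kappa'=\kappa\Omega-bsc$ and $x-s\kappa=c\Omega$. Hence
$$(w\kappa)'=-wbsc,\qquad (wc)'=-wx,\qquad (ws)'=wP. \tag{5}$$
Since $\kappa(\ell)=X>0$, the first identity shows that $\kappa>0$ on every quarter. We may therefore use $\varphi$ as a parameter, and we denote $\varphi$-derivatives by dots:
$$\dot x=c/\kappa,\qquad\dot y=s/\kappa .$$
In particular nearby values of $y_0$ also give quarters, which depend smoothly on $y_0$.

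Let $\xi$ and $\eta$ be the derivatives of $x$ and $y$ with respect to $y_0$, at fixed $\varphi$. Then $\xi(0)=0$, $\eta(0)=1$, and
$$\dot\xi=-cD/\kappa^2,\qquad \dot\eta=-sD/\kappa^2,\qquad D=s\xi-Bc\eta. \tag{6}$$
The Jacobi operator of the shrinker, acting on functions invariant under rotation, is
$$Lh=w^{-1}(wh')'+(\kappa^2+1+bc^2)h .$$

**Lemma 3.2.** *The function $h=c\eta-s\xi$ satisfies $h'=-\kappa(s\eta+c\xi)$ and $Lh=0$. Moreover, for any constant $y_1$,*
$$Lc=Bc,\qquad L(xs)=2c^2\kappa,\qquad L\big((y_1-y)c\big)=2s^2\kappa+\big((y_1-y)B-P\big)c .$$

*Proof.* The formula for $h'$ follows from (6), as does $(s\eta+c\xi)'=\kappa h-D/\kappa$. By (5),
$$(wh')'=w\big[bsc(s\eta+c\xi)+D-\kappa^2h\big].$$
Since $bsc(s\eta+c\xi)+D=-(1+bc^2)h$, we get $Lh=0$.

From $c'=-s\kappa$, $s'=c\kappa$ and the first identity in (5) we find $Lc=Bc$ and $Ls=s$. The remaining formulas follow from the other two identities in (5) and the rule
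$$L(g_1g_2)=g_1Lg_2+2g_1'g_2'+g_2\,w^{-1}(wg_1')' .\qquad ∎$$

The next proposition reduces the monotonicity of $X$ and $Y$ in $y_0$ to the monotonicity of one function along the curve.

**Proposition 3.3.** *On a quarter, let $v=1$, or let $v=y_1-y$ with $y_1\ge Y$. Suppose that*
$$E=\frac{L(vc)}{c^2\kappa}$$
*is positive and strictly increasing on $(0,\ell)$. Then $\xi>0$ on $(0,\ell]$ and $\eta(\ell)>0$.*

*Proof.* Form the Wronskians of $h$ with $c$, $xs$ and $vc$:
$$\begin{aligned}
\chi&=w(hc'-ch')=w\kappa\xi,\\
I_1&=w\big(h(xs)'-xs\,h'\big)=w(sch+x\kappa\eta),\\
I_2&=w\big(h(vc)'-vc\,h'\big)=v\chi+wchv' .
\end{aligned}$$
All three vanish at $0$. By Lemma 3.2,
$$\chi'=wBch,\qquad I_1'=2wc^2\kappa h,\qquad I_2'=wc^2\kappa Eh .$$
Since $h(0)=1$, the function $\xi$ is positive for small $\tau>0$. Let $\tau_1$ be its first zero in $(0,\ell)$, or let $\tau_1=\ell$ if there is none. On $(0,\tau_1)$ we have $(h/c)'=-\chi/(wc^2)<0$.

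If $h\ge0$ on $[0,\tau_1]$, then $\chi(\tau_1)>0$. This forces $\tau_1=\ell$ and $h(\ell)=-\xi(\ell)<0$, a contradiction. So there is $\tau_*\in(0,\tau_1)$ with $h>0$ on $[0,\tau_*)$ and $h<0$ on $(\tau_*,\tau_1)$. Hence
$$I_2(\tau_1)-\tfrac12E(\tau_*)I_1(\tau_1)=\int_0^{\tau_1}wc^2\kappa\,\big(E-E(\tau_*)\big)h\,d\tau<0 .$$
At $\tau_1$ we have $v\ge0$, $\chi\ge0$, $h\le0$ and $v'\le0$, so $I_2(\tau_1)\ge0$. Therefore $I_1(\tau_1)>0$, and this gives $\eta(\tau_1)>0$.

If $\xi(\tau_1)=0$, then $h(\tau_1)=c\eta\ge0$ and $h'(\tau_1)=-\kappa s\eta<0$. This makes $h$ positive just before $\tau_1$, which it is not. So $\xi(\tau_1)>0$ and $\tau_1=\ell$. ∎

## 4. Shrinking doughnuts

We now return to a symmetric doughnut, with the notation of Lemma 2.3. In the next two proofs, primes denote derivatives in $x$.

**Lemma 4.1.** *We have $u_+'<0<u_-'$ on $(0,X)$. Thus the graph of $u_-$ is an inner quarter, the graph of $u_+$ is an outer quarter, and the generating curve is strictly convex.*

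*Proof.* Critical points of $u_\pm$ are nondegenerate, since otherwise (1) gives $u_\pm\equiv\sqrt a$. By (1), local maxima lie above $\sqrt a$ and local minima lie below it.

Suppose that $u$, one of the two functions, has a critical point in $(0,X)$. Let $x_1$ be the last one, and let $x_0\ge0$ be the preceding critical point. On $[x_0,x_1]$ put
$$\varphi=\arctan|u'|,\qquad V=|u-u(x_1)| ,$$
so that $V'=-\tan\varphi$. We claim that on $(x_0,x_1)$
$$\varphi'<x\tan\varphi+\bar BV. \tag{7}$$

If $u=u_-$, then $u$ decreases from $u(x_0)>\sqrt a$ to $u(x_1)<\sqrt a$, and $\varphi'=x\tan\varphi+p(u)$. The force decreases, so Lemma 3.1 gives
$$W(u(x_1))<W(u(x_0))<W(a/u(x_0)).$$
Hence $u(x_1)<a/u(x_0)\le a/u$. It follows that $p(u)=u-a/u<V$, which implies (7).

If $u=u_+$, then $u$ increases to $u(x_1)>\sqrt a$, and $\varphi'=x\tan\varphi-p(u)$. Since $u(x_1)>u_-$ on the interval,
$$-p(u)<p(u(x_1))-p(u)=\Big(1+\frac a{u\,u(x_1)}\Big)V\le\bar BV .$$
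This proves (7) in both cases.

By Lemma 2.3 the other graph is steeper than $u$ on $(x_0,x_1)$, with slope of the same sign. Therefore
$$\mu:=\frac{u_-'-u_+'}{\Phi}=\frac{\tan(\varphi+\Phi)-\tan\varphi}{\Phi}\ge\sec^2\varphi\ge\frac{\tan\varphi}{\varphi}.$$
Let $\varrho=\Phi/d$ and $\varrho_1=\varphi/V$. By (2) and (7),
$$\varrho'=\bar B+\mu(x\varrho+\varrho^2),\qquad 
\varrho_1'<\bar B+\frac{\tan\varphi}{\varphi}(x\varrho_1+\varrho_1^2)\le\bar B+\mu(x\varrho_1+\varrho_1^2).$$
Since $\varrho(x_0)\ge0=\varrho_1(x_0)$, we get $\varrho\ge\varrho_1$ on $[x_0,x_1)$. But $\varphi$ has a simple zero at $x_1$ and $V$ has a double zero there, so $\varrho_1\to\infty$. This is impossible, because $\varrho(x_1)$ is finite.

So both graphs are quarters, and $\kappa>0$ on them by (5). ∎

The two quarters arrive at the tip with the same force. This lets us compare their slopes everywhere. Write $\tan\varphi_\pm=|u_\pm'|$.

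**Proposition 4.2.** *In a symmetric doughnut $R\ge\sqrt a$, and $\varphi_+\le\varphi_-$ on $[0,X)$.*

*Proof.* Let $F_\pm$ be the forces of the two graphs, and put $G=\log F_--\log F_+$. By Lemma 3.1,
$$G'=x(\tan^2\varphi_+-\tan^2\varphi_-),$$
and by (3), $G\to0$ as $x\to X$. Set $G(X)=0$. At a point where $\varphi_+=\varphi_-$ we have $G=\log W(u_-)-\log W(u_+)$ and
$$(\varphi_+-\varphi_-)'=p(u_+)+p(u_-)=(u_++u_-)\Big(1-\frac a{u_+u_-}\Big).$$

Let $(x_0,x_1)$ be a maximal interval on which $\varphi_+>\varphi_-$. The function $G$ is strictly increasing on it. The last formula gives $u_+u_-\ge a$ at $x_0$. If $x_1<X$, it gives $u_+u_-\le a$ at $x_1$.

Suppose first that $R<\sqrt a$. By (3) there is such an interval with $x_1=X$. At $x_0$ we have $u_-<\sqrt a$ and $u_+\ge a/u_-$, so
$$W(u_+)\le W(a/u_-)<W(u_-).$$
Thus $G(x_0)>0=G(X)$, a contradiction. Hence $R\ge\sqrt a$, and $u_+>\sqrt a$ on $[0,X)$.

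Now consider any such interval. If $x_1<X$, then $u_-\le a/u_+<\sqrt a$ at $x_1$. If $x_1=X$, then (3) excludes $R>\sqrt a$, so $R=\sqrt a$. In either case
$$u_-(x_1)\le\sqrt a,\qquad G(x_1)\le\Lambda(u_+(x_1)).$$
At $x_0$ we then have $a/u_+\le u_-<\sqrt a$, so $G(x_0)\ge\Lambda(u_+(x_0))$. Since $u_+$ decreases and $\Lambda$ increases, $G(x_0)>G(x_1)$. This is again a contradiction, so there is no such interval. ∎

The next lemma applies to any outer quarter, whether or not it belongs to a doughnut.

**Lemma 4.3.** *On an outer quarter with $R\ge\sqrt a$ we have $\Omega\le0$ and $x\le\sin\varphi$. The hypothesis of Proposition 3.3 holds with $v=1$.*

*Proof.* From (4),
$$\dot\kappa=\Omega-\frac{bsc}\kappa,\qquad\dot\Omega=\frac{1+bs^2}\kappa-\kappa .$$
So $Z=\kappa\Omega$ satisfies $\dot Z=\Omega^2-bsc\,\Omega/\kappa+1+bs^2-\kappa^2$, and
$$\ddot Z+4Z=\frac{2\Omega(1+bs^2)}{\kappa}-\frac{d}{d\varphi}\Big(\frac{bsc\,\Omega}{\kappa}\Big)+\dot b\,s^2+4bsc. \tag{8}$$
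Here $\dot b\ge0$, because $r$ decreases.

We have $\Omega=0$ at $\varphi=0$ and $\Omega=-p(R)\le0$ at $\varphi=\pi/2$. If $\Omega$ is positive somewhere, it is therefore positive on an interval $(\varphi_1,\varphi_2)$ and zero at both ends. Put $\psi=\varphi-\varphi_1$, multiply (8) by $\sin2\psi$, and integrate by parts over this interval. The left side gives
$$\dot Z(\varphi_2)\sin2(\varphi_2-\varphi_1)\le0 .$$
The right side gives
$$\int_{\varphi_1}^{\varphi_2}\Big[\frac{2\Omega}\kappa\big(\sin2\psi+bs\cos(\varphi-2\psi)\big)+(\dot b\,s^2+4bsc)\sin2\psi\Big]d\varphi .$$
This is positive, since $|\varphi-2\psi|\le\varphi\le\pi/2$. The contradiction shows that $\Omega\le0$.

In arclength, $(x^2+c^2)'=2c(x-s\kappa)=2c^2\Omega\le0$. Hence $x^2+c^2\le1$, that is, $x\le s$. Finally $\kappa$ and $c$ decrease and $B$ increases along the quarter. So $E=B/(c\kappa)$ is positive and strictly increasing. ∎

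Call a quarter *admissible* if it is outer with $R\ge\sqrt a$, or inner with $x\le\sin\varphi$ everywhere.

**Corollary 4.4.** *Both quarters of a symmetric doughnut are admissible, and $X\le1$.*

*Proof.* The outer quarter is admissible by Proposition 4.2. That proposition and Lemma 4.3 give $x\le\sin\varphi_+\le\sin\varphi_-$. ∎

## 5. Computation

It remains to verify the hypothesis of Proposition 3.3 on admissible inner quarters. These may cross the cylinder $r=\sqrt a$, and we treat the parts below and above it separately.

Fix an admissible inner quarter, and use $r$ as the parameter. Put
$$K=x\tan\varphi,\qquad J=\frac\kappa c=K+P,\qquad U=\frac x{sc}=\frac K{s^2},\qquad N=UJ,\qquad m=N-1 .$$
From (4) we have $\varphi_r=Jc/s$ and $x_r=c/s$. It follows that
$$K_r=N+1,\qquad J_r=N-b,\qquad U_r=2N-\frac m{s^2},\qquad c_r=-Jc. \tag{9}$$
At the starting point $x/s\to1/P$ and $J\to P$. So $N\to1$ there, and admissibility gives $P\ge1$ at the starting point.

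**Lemma 5.1.** *On an admissible inner quarter $N\ge1$. Where $r\le\sqrt a$ we also have $J\ge1/\sqrt2$ and $2rJ\ge1$.*

*Proof.* Consider first a point where $P\ge0$ and $N\ge1$. There $J\ge1/U=sc/x\ge c$. Also $J\ge Us^2\ge s^2/J$, so $J\ge s$. Hence $J\ge1/\sqrt2$, and $2rJ\ge1$ if $r\ge1/\sqrt2$. If $r<1/\sqrt2$, then $2rJ\ge2rP=2(a-r^2)>1$.

It follows that $2J^2>P/r$ at such a point. Indeed, if $\varphi>0$ then $J>P$. At the starting point $J=P\ge1$, and so $2rJ>1$. The inequality $2J^2>P/r$ also holds trivially where $P<0$.

Using (9) and $b-1=P/r$, we find
$$(sm)_r=s\,\frac{2J^2-P/r}{J}+sm\Big(J+U-\frac P{rJ}\Big).$$
The coefficient of $sm$ is bounded near the starting point, where $sm=0$. So $sm$ is initially positive. At any later zero its derivative would be positive, so there is no such zero. ∎

**Proposition 5.2.** *On an admissible inner quarter the hypothesis of Proposition 3.3 holds with $v=\max(R,\sqrt a)-r$.*

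*Proof.* By Lemma 3.2,
$$E=2\tan^2\varphi+\frac{vB-P}{c\kappa}.$$
We have $vB-P\ge0$. This is clear for $r\ge\sqrt a$, and for $r\le\sqrt a$ it follows from $P=(\sqrt a-r)(1+\sqrt a/r)\le vB$. So $E>0$.

Put
$$\Theta=2J+\frac bJ-U,\qquad e=\frac{2b}{rB}.$$
By (9), $(\log c\kappa)_r=-\Theta$ and $(\tan^2\varphi)_r=2J/c^2$. Also $(vB-P)_r=-vBe$. Therefore
$$c\kappa\,E_r=4J^2+(vB-P)(\Theta-e)-Pe. \tag{10}$$
We show that the right side is positive.

*Step 1: $r\le\sqrt a$.* Put $\lambda=r/\sqrt a\le1$. Then
$$J+\frac bJ\ge\frac2\lambda,\qquad U-J=\frac{xc}s-P\le1-P .$$
Since $a\ge1$, we also have $P\ge(1-\lambda^2)/\lambda$ and $e\le2/\big(\lambda(1+\lambda^2)\big)$. Hence
$$\Theta-e\ge\frac{1-\lambda^2}{\lambda}-\frac{(1-\lambda)^2}{1+\lambda^2}\ge0 .$$
By Lemma 5.1, $e<2/r\le4J$, and $P\le J$. So $Pe<4J^2$, and (10) is positive.

If $R\le\sqrt a$ we are done. Assume from now on that $R>\sqrt a$.

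*Step 2: bounds for $r\ge\sqrt a$.* Put $t=r-\sqrt a$ and $q=-P$. In this range $b\le1$ and $B\le2$, so $0\le q\le2t$. Since $rB\ge2\sqrt a\ge2$, we have $e\le b$.

At $t=0$ we have $N=x^2/c^2$, so $c\le x\le s$. Thus $s^2\ge1/2$ for all $t\ge0$. At $t=0$ we also have $K=J\ge1/\sqrt2$ and $U=J/s^2\le2J$.

By (9) and Lemma 5.1, for $t\ge0$,
$$2\le U_r\le N+1,\qquad J_r\ge m\ge0 .$$
Hence $m_r=JU_r+UJ_r\ge2J\ge\sqrt2$, and $m\ge\sqrt2\,t$. Now integrate $J_r\ge m$, $K_r=2+m$ and $(U-2J)_r\le2-m$. This gives
$$J\ge\frac{1+t^2}{\sqrt2},\qquad K\ge\frac{1+t^2}{\sqrt2}+2t,\qquad U-2J\le g(t):=2t-\frac{t^2}{\sqrt2}. \tag{11}$$

*Step 3: the height of the tip.* By (11), $q\le2t\le\sqrt2\,J$. So $K=J+q\le(1+\sqrt2)J$, and
$$K_r>N\ge KJ\ge\frac{K^2}{1+\sqrt2}.$$
Integrating up to the tip gives $R-r\le(1+\sqrt2)/K$. If the quarter extends beyond $t=0.8$, then $K>2.75$ there by (11), and $(1+\sqrt2)/2.75<0.9$. In every case, therefore, $R-\sqrt a<1.7$, and
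$$vB+q\le2(R-r)+2t<3.4 .$$

*Step 4: the sign of* (10) *for $r\ge\sqrt a$.* By (11) and $e\le b\le1$,
$$e-\Theta=U-2J+e-\frac bJ\le g(t)+\max\Big(0,\,1-\frac1J\Big).$$
The term $-Pe$ in (10) is nonnegative. If $e\le\Theta$ there is nothing more to prove. Otherwise, by Step 3, it suffices to show that
$$M(J):=4J^2-3.4\max\Big(0,\,1-\frac1J\Big)>3.4\,g(t).$$
The function $M$ is increasing. There are three cases.

- If $J\le1$, then $M(J)\ge2+4t^2$ by (11), while $3.4\,g(t)\le6.8t-2.4t^2$. The difference $6.4t^2-6.8t+2$ has negative discriminant.
- If $J\ge1$ and $t\le0.8$, then $M(J)\ge4$, while $3.4\,g(t)\le3.4\,g(0.8)<3.91$.
- If $t\ge0.8$, then $J>1.15$ by (11), so $M(J)>4.84$, while $3.4\,g(t)\le3.4\sqrt2<4.81$.

Thus $E_r>0$ throughout. ∎

We can now compare quarters which are far apart. In the next statement all quarters are of one kind, inner or outer. For inner quarters only $y_0>0$ is allowed.

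**Proposition 5.3.** *Suppose that $y_0=\bar y$ gives an admissible quarter. Then so does every $y_0\le\bar y$. On this range $X$ and $Y$ are strictly increasing functions of $y_0$.*

*Proof.* By Proposition 3.3, Lemma 4.3 and Proposition 5.2, every admissible quarter has $\xi>0$ on $(0,\ell]$ and $\eta(\ell)>0$. In particular $dX/dy_0>0$ and $dY/dy_0>0$ at admissible quarters.

We first show that admissibility persists when $y_0$ is decreased slightly. For an outer quarter this holds because $R=-Y$ increases. For an inner quarter, (6) gives $\dot\xi(0)=B/\kappa^2>0$. So by smooth dependence, $\xi>0$ for all $\varphi\in(0,\pi/2]$ and all nearby $y_0$. Decreasing $y_0$ therefore decreases $x$ at each fixed $\varphi$, and this preserves $x\le\sin\varphi$.

Next suppose that all $y_0\in(y_*,\bar y]$ give admissible quarters, where $y_*$ is an allowed value. On these quarters
$$0\le x\le X(\bar y),\qquad y_*\le y\le Y(\bar y).$$
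So they lie in a compact subset of $\{r>0\}$. Their lengths are bounded, because $x$ and $y$ are monotone along them. As $y_0\downarrow y_*$, a subsequence converges to an arc of the solution of (4) starting at $y_*$, on which $\varphi$ is nondecreasing and runs from $0$ to $\pi/2$.

On the limit arc $\varphi'(0)=P>0$, since $P$ is a decreasing function of $y$ and is positive at $\bar y$. Also $\varphi'=x>0$ wherever $\varphi=\pi/2$. So the limit is a quarter, and it is admissible because admissibility is a closed condition. Together with the previous paragraph, this proves the proposition. ∎

We now have all that is needed for the main result.

**Theorem 1.** *For each $n\ge2$ there is exactly one symmetric shrinking doughnut in $\mathbb R^{n+1}$. Its generating curve is strictly convex and lies in the strip $|x|\le1$. It has no nonzero Jacobi field invariant under the rotations and the reflection.*

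*Proof.* Existence is Theorem 2.1. Convexity is Lemma 4.1, and the bound on $x$ is Corollary 4.4.

Consider two symmetric doughnuts, with tips $(X,R)$ and $(\tilde X,\tilde R)$, where $X\le\tilde X$. All four quarters are admissible by Corollary 4.4. Suppose that $X<\tilde X$. Proposition 5.3 applied to the inner quarters gives $R<\tilde R$. Applied to the outer quarters it gives $-R<-\tilde R$. This is impossible, so $X=\tilde X$. By Proposition 5.3 again, corresponding quarters have the same starting point, and the doughnuts coincide.

Finally let $j$ be an invariant Jacobi field. On each quarter $Lj=0$ and $j'(0)=0$, so $j$ is a multiple of the function $h$ of Lemma 3.2. At the tip, $hh'=\kappa\xi\eta>0$ on both quarters. The two quarters arrive at the tip from opposite directions, so the two values of $jj'$ there have sum zero. Both multiples therefore vanish, and $j=0$. ∎

Corollary 2 follows from Theorem 1 and Theorem 2.2.
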